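\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\MM}{\mathbb M^\alpha}
\newcommand{\Hn}{\mathscr H^{n-1}}
\newcommand{\F}{\mathcal F}
\newcommand{\PJ}{\mathrm{PJ}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\res}{\,\llcorner\,}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[2]{\par\bigskip\noindent\emph{Step #1: #2.}\par\smallskip}

\begin{document}

\title{On the interior regularity of $\alpha$-mass minimizing hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
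We prove interior regularity for hypersurfaces with real multiplicities which minimize the $\alpha$-mass in $\R^n$, for every $n\geq2$ and every $\alpha\in(0,1)$. The support of a minimizer is Ahlfors regular, with constants depending only on $n$ and $\alpha$, and it is an analytic minimal hypersurface outside a closed set of dimension strictly less than $n-1$. Results of this kind were known for curves, or for multiplicities bounded away from zero.
\end{abstract}

\maketitle

\section{Introduction}

We study the cost of branched transport on surfaces of codimension one. Fix $n\ge2$, $\alpha\in(0,1)$ and an open set $\Omega\subset\R^n$. A \emph{rectifiable $(n-1)$-current} $T=[E,\xi,\theta]$ in $\Omega$ consists of a countably $(n-1)$-rectifiable set $E$, an orientation $\xi$, and a locally integrable multiplicity $\theta:E\to(0,\infty)$. Its \emph{$\alpha$-mass} is
\begin{equation}\label{e:mass}
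\MM(T):=\int_E\theta^\alpha\,d\Hn .
\end{equation}
We call $T$ \emph{$\alpha$-minimizing in $\Omega$} if it has no boundary in $\Omega$, its $\alpha$-mass is locally finite, and
\begin{equation}\label{e:min}
\MM(T\res B)\le\MM((T+S)\res B)
\end{equation}
for every ball $B\Subset\Omega$ and every rectifiable cycle $S$ supported in $B$. Solutions of Plateau's problem for $\MM$ have this property away from their boundary. For $n=2$ these are the optimal traffic paths of branched transport.

Since $\theta$ is an arbitrary positive real number, a bound on \eqref{e:mass} gives no bound on the area of $E$. A current of finite $\alpha$-mass may consist of infinitely many sheets, with smaller and smaller multiplicities, whose union is dense in $\Omega$. The first question in the regularity theory is whether a minimizer can look like this. To our knowledge it has been open for every $n\ge3$, as has the regularity of a minimizer near almost every point of $E$. We answer both questions.

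\begin{theorem}[Interior regularity]\label{t:main}
There exist $C,\eta>0$, depending only on $n$ and $\alpha$, with the following property. Let $T=[E,\xi,\theta]$ be $\alpha$-minimizing in $\Omega$ and let $K:=\supp(T)$. Then:
\begin{enumerate}
\item[(i)] $\Hn(K\setminus E)=0$ and, whenever $x\in K$ and $B(x,2r)\subset\Omega$,
\[
C^{-1}r^{n-1}\le\Hn(K\cap B(x,r))\le Cr^{n-1};
\]
\item[(ii)] there is a relatively closed set $\Sigma\subset K$, of Hausdorff dimension at most $n-1-\eta$, such that $K\setminus\Sigma$ is a real analytic minimal hypersurface on which $\theta$ is locally constant.
\end{enumerate}
\end{theorem}

The constant $C$ does not depend on the $\alpha$-mass of $T$ or on its multiplicities. The proof also allows for a volume term. These two features give the following consequences, in which $\PJ(\Omega)$ is the class of $BV_{loc}$ functions whose derivative has only a jump part.

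\begin{corollary}[Finite size and strong solutions]\label{c:main}
\leavevmode
\begin{enumerate}
\item[(a)] Let $T$ be supported in $B(0,R)$, have finite $\alpha$-mass, and minimize $\MM$ among the rectifiable currents with boundary $\partial T\neq0$. If $\Gamma:=\supp(\partial T)$, then
\[
\Hn(\supp(T)\setminus\Gamma)\le C(n,\alpha)\int_{B(0,2R)}\frac{dx}{\dist(x,\Gamma)}.
\]
In particular the support of $T$ has finite measure if $\Gamma$ is a compact Lipschitz submanifold of dimension $n-2$.
\item[(b)] Let $\Omega$ be bounded and $f\in L^\infty(\Omega)$. Every minimizer in $\PJ(\Omega)$ of
\[
\int_{J_u}|u^+-u^-|^\alpha\,d\Hn+\int_\Omega(u-f)^2\,dx
\]
is locally constant outside a relatively closed set $K$ of locally finite $\Hn$ measure. Moreover $\Hn(K\setminus J_u)=0$, and $K$ is a $C^1$ hypersurface outside a relatively closed set of dimension at most $n-1-\eta$.
\end{enumerate}
\end{corollary}

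\begin{remark}[Scope of the result]
Theorem \ref{t:main} is false for $\alpha=1$: if $h$ is an increasing pure jump function with a dense set of jumps, the derivative of $h(x_1)$ defines a mass minimizing current with support $\R^n$. For $\alpha<1$, the product of a planar branching point with $\R^{n-2}$ is minimizing, by slicing. Hence $\Sigma$ can have dimension $n-2$. We do not prove that $\eta=1$ is admissible, nor that $\theta$ takes finitely many values near points of $\Sigma$. Our argument is specific to codimension one. On the other hand it applies to more general $H$-masses, see Remark \ref{r:H}.
\end{remark}

\subsection{Background}
The $\alpha$-mass of one-dimensional currents was used by Xia \cite{Xia1} to model branched transport. The interior regularity of optimal networks, namely their structure of locally finite graph, is treated in \cite{Xia2} and \cite[Chapter 8]{BCM}. In higher dimension, currents with real multiplicities and finite $\alpha$-mass belong to White's theory of flat chains over normed groups \cite{W2}. Relaxation and approximation results for this functional are proved in \cite{CDRMS,CFM}.

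Regularity in higher dimension has been obtained when the density of the energy is bounded below. De Pauw and Hardt \cite{DH} studied Plateau's problem for $\MM$ with integer multiplicities (see also \cite{AX}). De Pauw and Z\"ust \cite{DZ} proved that regular points are dense for almost minimizing chains over a group whose set of norms is discrete and closed. Clusters of finitely many immiscible fluids are studied in \cite{W1,Leo}. Partitions in which every interface has the same weight, which corresponds to $\alpha=0$, are studied in \cite{CT,MT}; Corollary \ref{c:main}(b) extends to $\alpha>0$ the existence of strong solutions to that segmentation problem. A lower bound on the density is also a hypothesis of Allard's theorem \cite{All}, and it is the reason why the energy controls the size of the jump set in \cite{DGCL}. No such bound is available for \eqref{e:mass}.

\subsection{Strategy of the proof}
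Our starting point is the construction by which Colombo, De Rosa and Marchese \cite{CDRM} proved the stability of optimal traffic paths. They cut a minimizer along a slice of controlled energy and attach a better current to it. The attachment is cheap, because a slice of bounded $\alpha$-mass can be collapsed onto a grid at small cost. The conclusion then rests on the fact that a small multiplicity has little effect on the cost of a large one. We use this scheme once for every scale of multiplicity.

\subsubsection{Rounding and sewing}
Locally $T$ is the derivative of a function $u$. Inside a ball we collapse the values of $u$ onto a grid $P\subset\R$ with gaps at least $t$, and we sew the result to $u$ along a sphere. If the rounding thresholds are chosen at random, concavity shows that no jump becomes more expensive on average, while jumps much smaller than $t$ lose most of their cost. Thus the area of the sheets of multiplicity comparable to $t$ is bounded by $t^{-\alpha}$ times the cost of the connection (Lemma \ref{l:round}).

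\subsubsection{Cheap connections at most scales}
With an arithmetic grid this gives a bounded area at each dyadic scale, which cannot be summed. We therefore adapt the grid to the distribution of the values of $u$. The sum over all scales of the normalized connection costs is then bounded by an entropy (Lemma \ref{l:grids}). By the isoperimetric inequality, this entropy is at most the logarithm of the area to be estimated (Lemma \ref{l:entropy}). An area bounded by its own logarithm is bounded by a constant.

\subsubsection{Elimination of small chambers}
The same estimate, with two prescribed points in every grid, shows that if two values of $u$ fill most of a ball, then they fill a smaller ball entirely. There the problem reduces to the minimization of perimeter.

\subsubsection{Comparison with previous strategies}
In \cite{CDRM} one needs a single connection whose cost is small in absolute terms, and compactness provides it. Here the cost has to be small compared with $t^\alpha$, in a way which is summable in $t$. For this we borrow from the theory of metric embeddings the random choice of centers of \cite{CKR} and the telescoping of logarithms of \cite{FRT}. The elimination step is modeled on \cite{CT,Leo}, where the weights do not degenerate. The passage from porosity to a dimension estimate follows the theory of the Mumford--Shah functional, see \cite{Rig}.

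\section{Notation and preliminaries}

\subsection{Sets and functions}
We refer to \cite{AFP} for functions of bounded variation. We use the following notation.
\begin{itemize}
\item $B(x,r)$ is the open ball, $B_r:=B(0,r)$, and $|A|$ is the Lebesgue measure of $A$.
\item $\partial^*A$ is the reduced boundary of $A$, and $\Per(A;U)$ is its perimeter in $U$.
\item $J_u$ is the jump set of $u$, $u^\pm$ are the traces, and $z:=|u^+-u^-|$.
\item $\PJ(U)$ is the set of $u\in BV_{loc}(U)$ such that $|Du|$ is concentrated on $J_u$.
\item $\F(u;A):=\int_{J_u\cap A}z^\alpha\,d\Hn$.
\item $2^\Z$ is the set of integer powers of $2$.
\item $C$ and $c$ are positive constants depending only on $n$ and $\alpha$, which may change from line to line.
\end{itemize}
Inclusions between jump sets and reduced boundaries hold up to $\Hn$-null sets. We use the isoperimetric inequality in the form
\begin{equation}\label{e:iso}
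|A\cap B_R|^{1-1/n}\le C\big(\Per(A;B_R)+|A\cap B_R|\big),\qquad \tfrac12\le R\le\tfrac32 .
\end{equation}
The last term can be dropped if $|A\cap B_R|\le|B_R|/2$.

\subsection{Partitions and almost minimal boundaries}\label{s:facts}
We need three known facts.
\begin{enumerate}
\item[(P1)] Suppose that a partition of a ball into countably many sets has finite total perimeter. Then $\Hn$-almost every point either has density one for one of the sets, or lies in the reduced boundary of exactly two of them. If $u\in\PJ(B)$ and $\Hn(J_u)<\infty$, then countably many level sets of $u$ form such a partition of almost all of $B$, and its interfaces form $J_u$. In this case every union $A$ of level sets has finite perimeter, with $\partial^*A\cap B\subset J_u$. See \cite[Theorems 4.17 and 4.23]{AFP}, the latter applied to the truncations of $u$.
\item[(P2)] Consider a sequence of partitions of a ball with bounded total perimeters, each ordered by non-increasing volume. A subsequence converges in measure, set by set, to a partition with finite total perimeter \cite[Theorem 4.19]{AFP}.
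\item[(P3)] Call $A$ a \emph{$\Lambda$-minimal set} in a ball $B$ if $\Per(A;B)\le\Per(A';B)+\Lambda|A\triangle A'|$ whenever $A\triangle A'\Subset B$, and write $\partial A:=\supp|D1_A|$. In $B$, the set $\partial^*A$ is relatively open in $\partial A$ and is a $C^1$ hypersurface, which is analytic and minimal if $\Lambda=0$. If $\Lambda$-minimal sets $A_j$ converge in measure to $A$, then $A$ is $\Lambda$-minimal and every point of $\partial A\cap B$ is a limit of points of $\partial A_j$. If moreover $x_j\in\partial A_j$ converge to a point of $\partial^*A\cap B$, then $x_j\in\partial^*A_j$ for large $j$. See \cite[Chapters 21, 26 and 27]{Mag}.
\end{enumerate}

\subsection{From currents to functions}\label{s:red}
Given $\Lambda\ge0$, we call $u\in\PJ(\Omega)$ a \emph{$\Lambda$-minimizer} in $\Omega$ if, for every ball $B\Subset\Omega$, we have $\F(u;B)<\infty$ and
\begin{equation}\label{e:Lmin}
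\F(u;B)\le\F(v;B)+\Lambda\int_B|u-v|^\alpha\,dx
\end{equation}
for all $v\in\PJ(\Omega)$ with $\{u\ne v\}\Subset B$. This class is invariant under $u\mapsto au+b$. Rescaling $B(x,r)$ to $B_1$ replaces $\Lambda$ with $\Lambda r$.

Let $T=[E,\xi,\theta]$ be $\alpha$-minimizing in a ball, and let $\nu$ be the unit normal associated with $\xi$. Since $T$ has no boundary, the measure $\theta\nu\,\Hn\res E$ is curl free. Hence it equals $Du$ for some $u\in\PJ$, with $J_u=E$ and $z=\theta$. For $v$ as above, $D(v-u)$ corresponds to a cycle which is admissible in \eqref{e:min}. Thus $u$ is a $0$-minimizer, and $\supp(T)=\supp|Du|$.

For a $\Lambda$-minimizer $u$ we set $K:=\supp|Du|$. If $u$ takes only two values in a ball, then by \eqref{e:Lmin} its level sets are $\Lambda$-minimal there. We call $x\in K$ \emph{regular} if this happens in a ball centered at $x$, and $x$ lies in the reduced boundary of the two level sets. The other points of $K$ form the \emph{singular set} $\Sigma$. By (P3), $\Sigma$ is relatively closed and $K\setminus\Sigma$ is a $C^1$ hypersurface with locally constant jump, analytic and minimal if $\Lambda=0$. Theorem \ref{t:main} is therefore a consequence of the following statement.

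\begin{theorem}[Regularity of $\Lambda$-minimizers]\label{t:fun}
Let $u$ be a $\Lambda$-minimizer in $\Omega$. Then $\Hn(K\setminus J_u)=0$, and
\begin{equation}\label{e:ahl}
c\,r^{n-1}\le\Hn(K\cap B(x,r))\le Cr^{n-1}
\end{equation}
whenever $x\in K$, $B(x,2r)\subset\Omega$ and $\Lambda r\le1$. Moreover $\dim_{\mathscr H}\Sigma\le n-1-\eta$, where $\eta=\eta(n,\alpha)>0$.
\end{theorem}

\section{Preliminary results}\label{s:lemmas}

Throughout this section $u$ is a $1$-minimizer in $B_2$, and $\frac12\le r<R\le\frac32$.

\subsection{Sewing and rounding}
The first lemma estimates the cost of a connection along a spherical slice.

\begin{lemma}[Sewing along a sphere]\label{l:sew}
For every $v\in\PJ(B_R)$ we have
\begin{equation}\label{e:sew}
\frac1{R-r}\int_r^R\big(\F(u;B_\rho)-\F(v;B_\rho)\big)\,d\rho\le\frac3{R-r}\int_{B_R}|u-v|^\alpha\,dx .
\end{equation}
\end{lemma}

\begin{proof}
For almost every $\rho\in(r,R)$, neither $|Du|$ nor $|Dv|$ charges $\partial B_\rho$, and the traces of $u$ and $v$ on this sphere agree with their restrictions. The function equal to $v$ in $B_\rho$ and to $u$ elsewhere is admissible in \eqref{e:Lmin}. Hence
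\[
\F(u;B_\rho)\le\F(v;B_\rho)+\int_{\partial B_\rho}|u-v|^\alpha\,d\Hn+\int_{B_\rho}|u-v|^\alpha\,dx .
\]
We average over $\rho\in(r,R)$.
\end{proof}

A \emph{grid} is a non-empty set $P\subset\R$ with finitely many points in each bounded interval. Its \emph{gaps} are the bounded components of $\R\setminus P$.

\begin{lemma}[Gain from rounding]\label{l:round}
For every grid $P$ there is a symmetric Borel function $g_P:\R^2\to[0,\infty)$ such that, for $a<b$,
\begin{equation}\label{e:gain}
g_P(a,b)\ge(b-a)^\alpha-\sum_{I\text{ gap of }P}|I|^{\alpha-1}\,|I\cap[a,b]|,
\end{equation}
and
\begin{equation}\label{e:cacc}
\int_{J_u\cap B_r}g_P(u^+,u^-)\,d\Hn\le\frac6{R-r}\int_{B_R}\dist(u,P)^\alpha\,dx .
\end{equation}
\end{lemma}

\begin{proof}
For $s\in(0,1)$ and a gap $I=(p,p')$, consider the threshold $t_I(s):=p+s(p'-p)$. Define $\psi_s:\R\to P$ as follows. It is the identity on $P$. On the gap $I$ it equals $p$ up to $t_I(s)$, and $p'$ beyond. On an unbounded component of $\R\setminus P$ it equals the endpoint. Set
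\[
g_P(a,b):=|a-b|^\alpha-\int_0^1|\psi_s(a)-\psi_s(b)|^\alpha\,ds .
\]
For $a<b$, the difference $\psi_s(b)-\psi_s(a)$ is the sum of $|I|$ over the gaps with $a\le t_I(s)<b$. For a given gap this happens on a set of values of $s$ of measure $|I\cap[a,b]|/|I|$. Thus the mean of the difference is at most $b-a$, and Jensen's inequality gives $g_P\ge0$. The subadditivity of $t\mapsto t^\alpha$ gives \eqref{e:gain}.

For $a$ in the gap $(p,p')$, the mean of $|\psi_s(a)-a|$ is $2(a-p)(p'-a)/(p'-p)$. Therefore, for every $a\in\R$,
\begin{equation}\label{e:err}
\int_0^1|\psi_s(a)-a|\,ds\le2\,\dist(a,P),\qquad\int_0^1|\psi_s(a)-a|^\alpha\,ds\le2\,\dist(a,P)^\alpha .
\end{equation}

Let $v_s:=\psi_s\circ u$. By \eqref{e:err}, $v_s\in L^1(B_R)$ for almost every $s$. By the coarea formula, for every Borel set $A\subset B_R$,
\[
\int_0^1\sum_I|I|\,\big|D1_{\{u>t_I(s)\}}\big|(A)\,ds\le|Du|(A).
\]
We use this with $A=B_R$ and with $A=B_R\setminus J_u$. It follows that, for almost every $s$, the function $v_s$ is in $BV(B_R)$ and $|Dv_s|$ is concentrated on $J_u$. In particular $v_s\in\PJ(B_R)$. By Fubini's theorem, for almost every $s$ the traces $u^\pm$ avoid all thresholds $\Hn$-almost everywhere on $J_u$, so the traces of $v_s$ are $\psi_s(u^\pm)$. Consequently, for $\rho\in(r,R)$,
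\[
\int_0^1\big(\F(u;B_\rho)-\F(v_s;B_\rho)\big)\,ds=\int_{J_u\cap B_\rho}g_P(u^+,u^-)\,d\Hn\ge\int_{J_u\cap B_r}g_P(u^+,u^-)\,d\Hn .
\]
To obtain \eqref{e:cacc}, we apply \eqref{e:sew} to $v_s$, integrate in $s$, and use \eqref{e:err}.
\end{proof}

\subsection{Grids with summable connection costs}
For a probability measure $m$ on $\R$ and $\tau>0$, we define its \emph{entropy at scale $\tau$} by
\[
\mathcal E_\tau(m):=\int_\R\log\frac1{m((a-\tau,a+\tau))}\,dm(a).
\]

\begin{lemma}[Choice of the grids]\label{l:grids}
Let $P_0\subset\R$ be finite, possibly empty. Let $m$ be a probability measure on $\R$, and let $\tau\in2^\Z$. For $t\in2^\Z$ with $t\ge\tau$ there exist grids $P_t\supset P_0$ such that every point of $P_t\setminus P_0$ has distance at least $t$ from all other points of $P_t$, and
\begin{equation}\label{e:grids}
\sum_{t\in2^\Z,\ t\ge\tau}t^{-\alpha}\int_\R\dist(a,P_t)^\alpha\,dm(a)\le C\big(1+\mathcal E_\tau(m)\big).
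\end{equation}
\end{lemma}

\begin{proof}
Let $X_1,X_2,\dots$ be independent random variables with law $m$. To build $P_t$, we start from $P_0$ and examine the $X_i$ in order. We add $X_i$ if it has distance at least $t$ from all points already present. It suffices to bound the expectation of the left-hand side of \eqref{e:grids}.

Fix $a\in\supp(m)$. Write $\mu(\rho):=m((a-\rho,a+\rho))>0$ and $d:=\dist(a,P_0)\in[0,\infty]$. If $d<\infty$, then $\dist(a,P_t)\le d$, so the scales $t>d/2$ contribute at most
\[
\sum_{t\in 2^\Z,\ t>d/2}(d/t)^\alpha\le C .
\]

Now let $2t\le d$. Almost surely some $X_i$ is at distance less than $t$ from $a$. It is either added or within distance $t$ of $P_t$, hence $\dist(a,P_t)<2t$.

Let $\rho\le t$, and consider the first $X_i$ which falls in $(a-2t,a+2t)$. With probability $\mu(\rho)/\mu(2t)$ it lies in $(a-\rho,a+\rho)$. In that case it is added, because $P_0$ and all earlier variables have distance at least $2t$ from $a$. Hence
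\[
\mathbb P\big(\dist(a,P_t)\ge\rho\big)\le1-\frac{\mu(\rho)}{\mu(2t)}\le\min\Big\{1,\log\frac{\mu(2t)}{\mu(\rho)}\Big\}.
\]
Splitting the values of the distance dyadically, we get
\begin{equation}\label{e:dyadic}
\mathbb E\big[t^{-\alpha}\dist(a,P_t)^\alpha\big]\le\sum_{j=0}^\infty2^{(1-j)\alpha}\min\Big\{1,\log\frac{\mu(2t)}{\mu(2^{-j}t)}\Big\}.
\end{equation}

We fix $j$ and sum the minimum over $t\ge\tau$. There are $j$ scales with $2^{-j}t<\tau$, and each contributes at most $1$. For the other scales, the logarithm is the sum of $j+1$ consecutive increments $\log\mu(2\rho)-\log\mu(\rho)\ge0$, with $\rho\in2^\Z$ and $\rho\ge\tau$. Each increment occurs at most $j+1$ times, and the sum of all increments is $\log(1/\mu(\tau))$. Altogether,
\[
\mathbb E\Big[\sum_{t\ge\tau}t^{-\alpha}\dist(a,P_t)^\alpha\Big]\le C+\sum_{j=0}^\infty2^{(1-j)\alpha}(j+1)\Big(1+\log\frac1{\mu(\tau)}\Big).
\]
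We conclude by integrating with respect to $m$.
\end{proof}

To bound the entropy we introduce the truncated area
\[
S_\tau(\rho):=\int_{J_u\cap B_\rho}\min\{1,z/\tau\}\,d\Hn .
\]
For $\rho<2$ it is finite, being at most $|Du|(B_\rho)/\tau$. It increases to $\Hn(J_u\cap B_\rho)$ as $\tau\downarrow0$.

\begin{lemma}[Entropy and area]\label{l:entropy}
Let $A\subset B_R$ have measure $V>0$, and let $m$ be the probability measure $m(I):=|A\cap\{u\in I\}|/V$. Then
\[
\mathcal E_\tau(m)\le n\log\frac{C(1+S_\tau(R))}{V}.
\]
\end{lemma}

\begin{proof}
For $s\in(0,\tau)$ and $i\in\Z$, let $I_i:=(s+i\tau,s+(i+1)\tau]$ and $A_i:=\{u\in I_i\}$. By the coarea formula, for almost every $s$ each $A_i$ has finite perimeter in $B_R$, and $\partial^*A_i\subset J_u$. For almost every $s$, almost every point of $J_u$ lies in two of these boundaries if $u^+$ and $u^-$ belong to different intervals, and in none otherwise. The first case occurs for a fraction $\min\{1,z/\tau\}$ of the values of $s$. We can thus choose $s$ such that $\sum_i\Per(A_i;B_R)\le2S_\tau(R)$. By \eqref{e:iso},
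\[
\sum_i|A_i\cap B_R|^{1-1/n}\le C(1+S_\tau(R)).
\]
Let $m_i:=m(I_i)\le|A_i\cap B_R|/V$. If $a\in I_i$, then $I_i\subset(a-\tau,a+\tau)$. By Jensen's inequality,
\[
\mathcal E_\tau(m)\le n\sum_im_i\log m_i^{-1/n}\le n\log\sum_im_i^{1-1/n}\le n\log\frac{C(1+S_\tau(R))}{V^{1-1/n}} .
\]
The claim follows, since $V\le|B_{3/2}|$.
\end{proof}

\subsection{Jumps of height close to one}
If a grid must contain $0$ and $1$, rounding gains little on jumps from a value near $0$ to a value near $1$. We treat these with a second competitor. Let
\[
\varphi(z):=\tfrac12\big(|z-1|^\alpha+(z+1)^\alpha\big)-z^\alpha,\qquad z\ge0.
\]
Then $\varphi\le1$ by subadditivity, and $\varphi(1)=2^{\alpha-1}-1<0$. We fix $\delta=\delta(\alpha)\in(0,1)$ such that $\varphi(z)\le\varphi(1)/2$ for $|z-1|<\delta$, and we set
\[
W:=\{x\in J_u:|z(x)-1|\ge\delta\}.
\]

\begin{lemma}[Shifting a union of chambers]\label{l:shift}
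Let $A$ have finite perimeter in $B_R$, with $\partial^*A\cap B_R\subset J_u$. Then
\[
\Per(A;B_r)\le C\,\Hn(W\cap B_R)+\frac{C}{R-r}\,|A\cap B_R| .
\]
\end{lemma}

\begin{proof}
The functions $u+1_A$ and $u-1_A$ have the same jumps as $u$ outside $\partial^*A$. At almost every point of $\partial^*A$, their jumps have heights $|z-1|$ and $z+1$, in some order. We apply \eqref{e:sew} to both functions and take the mean:
\[
-\frac1{R-r}\int_r^R\int_{\partial^*A\cap B_\rho}\varphi(z)\,d\Hn\,d\rho\le\frac3{R-r}\,|A\cap B_R| .
\]
The left-hand side is at least $\frac12|\varphi(1)|\,\Hn(\partial^*A\cap B_r\setminus W)-\Hn(W\cap B_R)$. This bounds the part of $\partial^*A\cap B_r$ outside $W$. The remaining part is contained in $W\cap B_R$.
\end{proof}

\section{Proof of Theorem \ref{t:fun}}\label{s:proof}

In Steps 1, 2, 3 and 5, $u$ is a $1$-minimizer in $B_2$. By rescaling, the conclusions apply to a $\Lambda$-minimizer in every ball $B(x,2r)\subset\Omega$ with $\Lambda r\le1$.

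\step{1}{Summing the gains over all scales}

We treat two cases at once. Either $P_0=\emptyset$ and $W_0:=J_u$, or $P_0=\{0,1\}$ and $W_0:=W$. Put $V(\rho):=|\{u\notin P_0\}\cap B_\rho|$. We claim that, for $\tau\in2^\Z$ and $\frac12\le r<R\le\frac32$,
\begin{equation}\label{e:key}
\int_{W_0\cap B_r}\min\{1,z/\tau\}\,d\Hn\le\frac{C\,V(R)}{R-r}\,\log\frac{C(1+S_\tau(R))}{V(R)} .
\end{equation}
If $V(R)=0$, then $P_0=\{0,1\}$ and $W_0\cap B_R$ is negligible; in this case we read the right-hand side as zero.

Otherwise, let $m$ be the measure of Lemma \ref{l:entropy} for $A=\{u\notin P_0\}\cap B_R$. Let $P_t$ be the grids given by Lemma \ref{l:grids}. Every gap of $P_t$ has length at least $t$, except possibly $(0,1)$ in the second case. This gap contributes at most $\min\{z,1\}$ to the sum in \eqref{e:gain}. On $W$ we have $\min\{z,1\}\le(1-c_0)z^\alpha$, where
\[
c_0:=\min\{1-(1-\delta)^{1-\alpha},\,1-(1+\delta)^{-\alpha}\}>0 .
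\]
In both cases, therefore,
\[
g_{P_t}(u^+,u^-)\ge c_0z^\alpha-t^{\alpha-1}z\qquad\text{on }W_0 .
\]
Define $L>1$ by $L^{\alpha-1}=c_0/2$. For $t\ge Lz$ the right-hand side is at least $c_0z^\alpha/2$. We use this for the smallest $t\in2^\Z$ with $t\ge\max\{\tau,Lz\}$, and we use $g_{P_t}\ge0$ for the other scales. This yields
\begin{equation}\label{e:sumgain}
\sum_{t\ge\tau}t^{-\alpha}g_{P_t}(u^+,u^-)\ge c\min\{1,(z/\tau)^\alpha\}\ge c\min\{1,z/\tau\}\qquad\text{on }W_0 .
\end{equation}
Since $P_t\supset P_0$, we have
\[
\int_{B_R}\dist(u,P_t)^\alpha\,dx=V(R)\int_\R\dist(a,P_t)^\alpha\,dm(a).
\]
We multiply \eqref{e:cacc}, with $P=P_t$, by $t^{-\alpha}$ and sum over $t\ge\tau$. Then \eqref{e:key} follows from \eqref{e:sumgain}, \eqref{e:grids} and Lemma \ref{l:entropy}.

\step{2}{Upper bound for the area}

We take $P_0=\emptyset$ in \eqref{e:key}, so that $V(R)=|B_R|$. For $1\le r<R\le\frac32$, Young's inequality gives
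\[
S_\tau(r)\le\frac{C}{R-r}\big(1+S_\tau(R)\big)^{1/2}\le\frac12S_\tau(R)+\frac{C}{(R-r)^2}.
\]
We iterate along the radii $r_k:=\frac32-\frac12(\frac34)^k$ and obtain
\[
S_\tau(1)\le2^{-k}S_\tau(\tfrac32)+C\sum_{i=0}^{k-1}\Big(\frac89\Big)^i .
\]
Since $S_\tau(\frac32)$ is finite, we can let $k\to\infty$, and then $\tau\to0$. The result is
\begin{equation}\label{e:upper}
\Hn(J_u\cap B_1)\le C .
\end{equation}
In particular, (P1) applies to $u$ in $B_1$.

\step{3}{Elimination of small chambers}

We claim that there is $\e_0=\e_0(n,\alpha)>0$ such that, for all $p,q\in\R$,
\begin{equation}\label{e:elim}
|\{u\notin\{p,q\}\}\cap B_1|\le\e_0\quad\Longrightarrow\quad u\in\{p,q\}\ \text{ a.e. in }B_{1/2}.
\end{equation}
The case $p=q$ follows from the case $p\neq q$, by choosing for $q$ a value whose level set is negligible. After an affine change of $u$, we may thus assume $\{p,q\}=\{0,1\}$.

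Let $A:=\{u\notin\{0,1\}\}$ and $V(\rho):=|A\cap B_\rho|$. By (P1), Lemma \ref{l:shift} applies to $A$ for radii up to $1$. Let $\frac12\le r<R\le1$ and $R':=(r+R)/2$. We use \eqref{e:key} with $P_0=\{0,1\}$ and radii $R'<R$. We bound $S_\tau(R)$ by \eqref{e:upper} and let $\tau\to0$:
\[
\Hn(W\cap B_{R'})\le\frac{C\,V(R)}{R-r}\log\frac{C}{V(R)}\le\frac{C}{R-r}V(R)^{1-\frac1{2n}} .
\]
Combining this with Lemma \ref{l:shift}, for the radii $r<R'$, and with \eqref{e:iso}, we get
\[
V(r)^{1-\frac1n}\le\frac C{R-r}\,V(R)^{1-\frac1{2n}} .
\]
Hence the numbers $V_k:=V(\frac12+2^{-k-1})$ satisfy
\[
V_{k+1}\le C^{k+1}V_k^{1+\frac1{2n-2}} .
\]
If $V_0=V(1)$ is below a threshold $\e_0$ depending only on $n$ and $\alpha$, then $V_k\to0$. This proves \eqref{e:elim}.

\step{4}{Lower bound for the area}

Let $u$ be a $1$-minimizer in $B_2$ with $0\in K$. Let $A^1,A^2,\dots$ be its level sets in $B_1$, ordered by non-increasing volume. Since $u$ is not constant in $B_{1/2}$, \eqref{e:elim} with $p=q$ gives
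\begin{equation}\label{e:nontriv}
|B_1\setminus A^1|>\e_0 .
\end{equation}
For $i\ge2$ we have $|A^i|\le|B_1|/2$. By the relative isoperimetric inequality and (P1),
\[
\e_0^{1-1/n}\le\sum_{i\ge2}|A^i|^{1-1/n}\le C\sum_{i\ge2}\Per(A^i;B_1)\le C\,\Hn(J_u\cap B_1).
\]

We now return to a $\Lambda$-minimizer in $\Omega$. By rescaling, the last inequality and \eqref{e:upper} give \eqref{e:ahl} with $J_u$ in place of $K$. The locally finite measure $\Hn\res J_u$ has $(n-1)$-dimensional density zero at $\Hn$-almost every point outside $J_u$. On the other hand, its lower density is positive at every point of $K$. Hence $\Hn(K\setminus J_u)=0$. Since $J_u\subset K$, \eqref{e:ahl} follows.

\step{5}{Porosity of the singular set}

We claim that there is $\kappa=\kappa(n,\alpha)\in(0,1)$ with the following property. If $0\in K$, then there exists $y\in K$ such that
\begin{equation}\label{e:porous}
B(y,\kappa)\subset B_1\setminus\Sigma .
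\end{equation}
Suppose not. Then there are $1$-minimizers $u_j$ in $B_2$, with $0\in K_j$, such that every ball $B(y,1/j)\subset B_1$ centered on $K_j$ contains a singular point of $u_j$.

Order the level sets $A_j^1,A_j^2,\dots$ of $u_j$ in $B_1$ by non-increasing volume. By \eqref{e:upper} and (P2), along a subsequence they converge to a partition $A^1,A^2,\dots$ of $B_1$ with finite total perimeter. By \eqref{e:nontriv}, at least two of the limit sets have positive measure. Thus (P1) gives indices $i\ne l$ and a point $y\in B_1\cap\partial^*A^i\cap\partial^*A^l$. Both sets have density $\frac12$ at $y$, so we can fix $\rho>0$ with $B(y,2\rho)\subset B_1$ and
\[
|B(y,\rho)\setminus(A^i\cup A^l)|<\e_0\rho^n .
\]
For large $j$ the same inequality holds for $A_j^i$ and $A_j^l$. By \eqref{e:elim}, applied at scale $\rho$, the function $u_j$ takes at most two values in $B(y,\rho/2)$. In this ball $A^i_j$ is a $1$-minimal set, $K_j=\partial A_j^i$, and the points of $\partial^*A^i_j$ are regular.

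By (P3) there are points $y_j\in K_j$ with $y_j\to y$. By assumption there are singular points $x_j\in B(y_j,1/j)$. They converge to $y\in\partial^*A^i$, so (P3) gives $x_j\in\partial^*A^i_j$ for large $j$. This is a contradiction.

\step{6}{Dimension of the singular set}

Let $u$ be a $\Lambda$-minimizer in $\Omega$, and let $Z\subset\Sigma$ be compact and non-empty. For small $\rho$, depending on $Z$ and $\Lambda$, set
\[
\Phi(\rho):=\Hn\big(K\cap\{\dist(\cdot,Z)<\rho\}\big).
\]
Let $x_1,\dots,x_N$ be a maximal $2\rho$-separated subset of $Z$. The balls $B(x_i,\rho)$ are disjoint, and the balls $B(x_i,3\rho)$ cover the $\rho$-neighborhood of $Z$. By \eqref{e:ahl},
\begin{equation}\label{e:count}
cN\rho^{n-1}\le\Phi(\rho)\le CN\rho^{n-1}.
\end{equation}
By \eqref{e:porous}, each $B(x_i,\rho)$ contains a ball $B(y_i,\kappa\rho)$, with $y_i\in K$, which does not meet $Z$. The balls $B(y_i,\kappa\rho/2)$ are disjoint and lie in $\{\kappa\rho/2\le\dist(\cdot,Z)<\rho\}$. Using \eqref{e:ahl} and \eqref{e:count}, we find
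\[
\Phi(\rho)-\Phi(\kappa\rho/2)\ge cN\rho^{n-1}\ge c_1\Phi(\rho),
\]
with $c_1=c_1(n,\alpha)\in(0,\frac12)$. Define $\eta>0$ by $(\kappa/2)^\eta=1-c_1$. Then $\Phi(\rho)=O(\rho^\eta)$ as $\rho\to0$, and \eqref{e:count} gives $N=O(\rho^{-(n-1-\eta)})$. Hence $Z$ has dimension at most $n-1-\eta$. The same bound holds for $\Sigma$, which is a countable union of compact sets.

This completes the proof of Theorem \ref{t:fun} and, by \S\ref{s:red}, that of Theorem \ref{t:main}.\qed

\begin{proof}[Proof of Corollary \ref{c:main}]
(a) Write $d:=\dist(\cdot,\Gamma)$, so that $d\le2R$ on $\supp(T)$. By Vitali's covering lemma there are points $x_i\in\supp(T)\setminus\Gamma$ such that the balls $B(x_i,d(x_i)/10)$ are disjoint and the balls $B(x_i,d(x_i)/2)$ cover $\supp(T)\setminus\Gamma$. The current $T$ is $\alpha$-minimizing in $\R^n\setminus\Gamma$. By Theorem \ref{t:main}(i),
\[
\Hn(\supp(T)\setminus\Gamma)\le C\sum_id(x_i)^{n-1}\le C\sum_i\int_{B(x_i,d(x_i)/10)}\frac{dx}{d(x)}\le C\int_{B(0,2R)}\frac{dx}{d(x)} .
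\]
If $\Gamma$ is a compact Lipschitz submanifold of dimension $n-2$, then $|\{d<\rho\}|=O(\rho^2)$ as $\rho\to0$, and the last integral is finite.

(b) Let $M:=\|f\|_\infty$. Truncation at $\pm M$ does not increase the jump term, and it strictly decreases the volume term of any function that it changes. Hence every minimizer $u$ satisfies $|u|\le M$. Let $v$ be as in \eqref{e:Lmin}, and let $\bar v$ be its truncation. Then
\[
\F(u;B)-\F(v;B)\le\F(u;B)-\F(\bar v;B)\le4M\int_B|u-\bar v|\,dx\le4M(2M)^{1-\alpha}\int_B|u-v|^\alpha\,dx .
\]
Thus $u$ is a $\Lambda$-minimizer, and Theorem \ref{t:fun} applies.
\end{proof}

\begin{remark}[$H$-masses]\label{r:H}
Theorems \ref{t:main} and \ref{t:fun} remain true if $t^\alpha$ is replaced by a concave function $H:[0,\infty)\to[0,\infty)$, not identically zero, such that $H(t)/t^\gamma$ is non-decreasing and $H(t)/t^\beta$ is non-increasing for some $0<\gamma\le\beta<1$. The constants then depend on $n$, $\gamma$ and $\beta$. The class of such functions is invariant under $H\mapsto H(\lambda\,\cdot)/H(\lambda)$, so we may assume $H(1)=1$, and the normalization of Step 3 is still allowed. The other changes are the following.
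\begin{itemize}
\item Lemmas \ref{l:sew} and \ref{l:round} use only concavity. In \eqref{e:gain} the factor $|I|^{\alpha-1}$ becomes $H(|I|)/|I|$.
\item The weights $t^{-\alpha}$ become $1/H(t)$. In Lemma \ref{l:grids} we use $H(2^{1-j}t)\le2\cdot2^{-j\gamma}H(t)$ in \eqref{e:dyadic}. The same inequality gives $\sum_{t>d/2}H(d)/H(t)\le C$.
\item In Lemma \ref{l:shift} we still have $\varphi\le1$. For $|z-1|<\delta$ we have $\varphi(z)\le\frac12(\delta^\gamma+(2+\delta)^\beta)-(1-\delta)$, which is negative if $\delta$ is small.
\item In Step 1 we take $c_0:=\min\{1-(1-\delta)^{1-\beta},1-(1+\delta)^{-\gamma}\}$ and $L^{\beta-1}=c_0/2$. For $t\ge Lz$ we have $zH(t)/t\le c_0H(z)/2$. Finally, \eqref{e:sumgain} follows from $H(z)/H(t)\ge z/t$ for $z\le t$.
\end{itemize}
Lemma \ref{l:entropy} and Steps 2--6 are unchanged.
\end{remark}

\begin{thebibliography}{99}

\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

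\bibitem{AX} E. Alvarado, Q. Xia, \emph{Partial Plateau's problem with $H$-mass}, arXiv:2305.05730.

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{BCM} M. Bernot, V. Caselles, J.-M. Morel, \emph{Optimal transportation networks}, Lecture Notes in Math. 1955, Springer, 2009.

\bibitem{CKR} G. Calinescu, H. Karloff, Y. Rabani, \emph{Approximation algorithms for the $0$-extension problem}, SIAM J. Comput. 34 (2005), 358--372.

\bibitem{CFM} A. Chambolle, L. A. D. Ferrari, B. Merlet, \emph{Strong approximation in $h$-mass of rectifiable currents under homological constraint}, arXiv:1806.05046.

\bibitem{CDRM} M. Colombo, A. De Rosa, A. Marchese, \emph{On the well-posedness of branched transportation}, Comm. Pure Appl. Math. 74 (2021), 833--864.

\bibitem{CDRMS} M. Colombo, A. De Rosa, A. Marchese, S. Stuvard, \emph{On the lower semicontinuous envelope of functionals defined on polyhedral chains}, Nonlinear Anal. 163 (2017), 201--215.

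\bibitem{CT} G. Congedo, I. Tamanini, \emph{On the existence of solutions to a problem in multidimensional segmentation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 8 (1991), 175--195.

\bibitem{DGCL} E. De Giorgi, M. Carriero, A. Leaci, \emph{Existence theorem for a minimum problem with free discontinuity set}, Arch. Rational Mech. Anal. 108 (1989), 195--218.

\bibitem{DH} T. De Pauw, R. Hardt, \emph{Size minimization and approximating problems}, Calc. Var. Partial Differential Equations 17 (2003), 405--442.

\bibitem{DZ} T. De Pauw, R. Z\"ust, \emph{Partial regularity of almost minimizing rectifiable $G$ chains in Hilbert space}, Amer. J. Math. 141 (2019), 1591--1705.

\bibitem{FRT} J. Fakcharoenphol, S. Rao, K. Talwar, \emph{A tight bound on approximating arbitrary metrics by tree metrics}, J. Comput. System Sci. 69 (2004), 485--497.

\bibitem{Leo} G. P. Leonardi, \emph{Infiltrations in immiscible fluids systems}, Proc. Roy. Soc. Edinburgh Sect. A 131 (2001), 425--436.

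\bibitem{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{MT} U. Massari, I. Tamanini, \emph{On the finiteness of optimal partitions}, Ann. Univ. Ferrara Sez. VII 39 (1993), 167--185.

\bibitem{Rig} S. Rigot, \emph{Big pieces of $C^{1,\alpha}$-graphs for minimizers of the Mumford--Shah functional}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 29 (2000), 329--349.

\bibitem{W1} B. White, \emph{Existence of least-energy configurations of immiscible fluids}, J. Geom. Anal. 6 (1996), 151--161.

\bibitem{W2} B. White, \emph{The deformation theorem for flat chains}, Acta Math. 183 (1999), 255--271.

\bibitem{Xia1} Q. Xia, \emph{Optimal paths related to transport problems}, Commun. Contemp. Math. 5 (2003), 251--279.

\bibitem{Xia2} Q. Xia, \emph{Interior regularity of optimal transport paths}, Calc. Var. Partial Differential Equations 20 (2004), 283--299.

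\end{thebibliography}

\end{document}
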